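\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[english]{babel}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand\dem{\noindent\textbf{Proof: }}
\newcommand\Def{\medskip\noindent\textbf{Definition: }}
\newcommand\rem{\medskip\noindent\textbf{Remark: }}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\T{\mathbb{T}}
\newcommand\om[1]{\langle #1,\omega\rangle}
\newcommand\tht[1]{\langle #1,\theta\rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sgn}{sgn}

\title{The Deift conjecture for small quasi-periodic data under a Brjuno--R\"ussmann condition and beyond}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\textbf{Abstract:} Deift conjectured that solutions of the KdV equation with almost periodic initial data are almost periodic in time. For small analytic quasi-periodic data this is known when the frequency is diophantine. We prove it for every Brjuno frequency vector, in any dimension. For two frequencies we prove it whenever the exponential rate $\beta(\omega)$ of the small divisors is less than the width $r$ of analyticity. The solution, minus its mean, even has an almost periodic primitive, and for this property the threshold $r=\beta(\omega)$ is sharp. The proof extends the P\"oschel--R\"ussmann scheme for cocycles of Chavaudret and Marmi to all rotation numbers, and uses a criterion for almost periodicity which does not require a homogeneous spectrum.

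\tableofcontents

\section{Introduction}

The Korteweg--de Vries equation with quasi-periodic initial data is the problem
\begin{equation}\label{kdv}
\partial_tu=6u\,\partial_xu-\partial_x^3u,\qquad u(x,0)=U(x\omega),
\end{equation}
where $U$ is a real function on $\T^d=\R^d/2\pi\Z^d$ and $\omega\in\R^d$ is rationally independent. We take $U$ in the space $C^\omega_r$ of functions whose weighted norm
$$|U|_r=\sum_{m\in\Z^d}|\hat U(m)|e^{r|m|},\qquad |m|=|m_1|+\dots+|m_d|,$$
is finite. Almost periodicity is always meant in the uniform sense of Bohr.

\bigskip\noindent
Smooth periodic data evolve almost periodically in time \cite{MT}, and Deift \cite{De} conjectured that almost periodic data do so too. Some restriction is needed: a bounded solution may lose its almost periodicity in space \cite{CKV}, and smooth limit-periodic counterexamples have been announced in \cite{LP}. For quasi-periodic data, global existence was obtained in \cite{DG} and led to the following result \cite{BDGL}.

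\begin{thm}[Binder, Damanik, Goldstein, Luki\'c]\label{bdgl}
Let $r>0$ and let $\omega$ be diophantine. If $|U|_r$ is small enough, then \eqref{kdv} has a global solution, which is almost periodic in time.
\end{thm}

\noindent
The question studied here is how far the diophantine condition can be relaxed. The vector $\omega$ is a \emph{Brjuno vector} if there is an increasing function $\Psi\geq1$ such that
\begin{equation}\label{brjuno}
\forall m\in\Z^d\setminus\{0\},\ \ |\om m|\geq\frac1{\Psi(|m|)},\qquad\int_1^\infty\frac{\log\Psi(t)}{t^2}\,dt<\infty .
\end{equation}
Smaller divisors are measured by
$$\beta(\omega)=\limsup_{|m|\to\infty}\frac{-\log|\om m|}{|m|}.$$
Brjuno vectors have $\beta(\omega)=0$, and the converse is false.

\bigskip\noindent
The known proofs of almost periodicity show that the operator $-\partial_x^2+U(x\omega)$ is reflectionless and that its spectrum is thick, and then apply inverse spectral theory \cite{SY,BDGL,EVY}. For quasi-periodic data, thickness is obtained by proving that the spectrum is homogeneous in the sense of Carleson. To our knowledge, this has been done for KdV only with diophantine frequencies; the recent results for the defocusing mKdV equation \cite{LL} make the same assumption. On the lattice with one frequency, Leguil, You, Zhao and Zhou \cite{LYZZ} treated the Toda flow when $\beta=0$, and Liu and Shi \cite{LS} estimated the gaps when $\beta$ is small compared with the width of analyticity. Homogeneity cannot be expected for all exponentially small divisors, as is shown in \cite{ALSZ} for the almost Mathieu operator.

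\bigskip\noindent
We prove:

\begin{thm}\label{main}
Let $r>0$ and assume that
\begin{enumerate}
\item[(i)] $\omega\in\R^d$ is a Brjuno vector, or
\item[(ii)] $d=2$ and $\beta(\omega)<r$.
\end{enumerate}
There exists $\epsilon_*>0$, depending only on $\omega$ and $r$, such that if $|U|_r\leq\epsilon_*$, then \eqref{kdv} has a unique bounded solution $u$ on $\R^2$. It is smooth and almost periodic on $\R^2$, and $u(x,t)=\mathcal U(x\omega,t)$ where $t\mapsto\mathcal U(\cdot,t)\in C^0(\T^d)$ is almost periodic. Moreover
\begin{equation}\label{prim}
u=\hat U(0)+\partial_x\Gamma\quad\text{with $\Gamma$ almost periodic on $\R^2$.}
\end{equation}
\end{thm}

\noindent
For instance, the conjecture holds for $\epsilon(\cos\omega_1x+\cos\omega_2x)$ with $\epsilon$ small as soon as $\beta(\omega)$ is finite. The range in (ii) cannot be enlarged, except possibly at its endpoint:

\begin{cor}\label{sharp}
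Let $d=2$. If $r>\beta(\omega)$, all small enough data in $C^\omega_r$ have a solution satisfying \eqref{prim}. If $r<\beta(\omega)$, there are arbitrarily small data in $C^\omega_r$ which have none.
\end{cor}

\noindent
The second assertion is elementary and concerns \eqref{prim} only. We do not prove that $u$ itself can fail to be almost periodic when $r<\beta(\omega)$.

\bigskip\noindent
Our starting point is the work of Chavaudret and Marmi \cite{CM}, who extended Eliasson's reducibility theorem \cite{El} to Brjuno vectors by adapting the method of R\"ussmann and P\"oschel \cite{R,P} to cocycles. In that method the perturbation decreases, in weighted norms, because its low harmonics are removed and the strip shrinks slightly; condition \eqref{brjuno} makes the total loss small. In \cite{CM} each resonance halves the strip, and a condition on the rotation number ensures that there are finitely many resonances. We need all energies in the spectrum. We therefore keep the resonant harmonic in the normal form instead of rotating it away. A resonance then costs only a power of a small divisor. In case (ii), the scales at which the divisors are too small are crossed by Floquet theory, an idea of Hou and You \cite{HY}. These steps are the subject of Section \ref{step}.

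In Section \ref{iter} we iterate them and use the rotation number to locate and measure the gaps. Homogeneity is replaced by an estimate on the spectral measures of all finite-gap approximations: a set of Lebesgue measure $e^{-\tau}$ has mass $O(\tau^{-1-\varkappa})$, for some $\varkappa>0$. In case (ii), it is the inequality $r>\beta(\omega)$ which makes $\varkappa$ positive. In Section \ref{ap} we deduce that the finite-gap solutions are equicontinuous functions of their angle variables, which gives the theorem.

\section{The basic steps}\label{step}

\subsection{Definitions and notations}

We fix $r'\in(0,r)$. In case (ii) we choose it, together with a number $\beta'$, so that $\beta(\omega)<\beta'<r'$. The letters $C,c$ denote positive constants depending only on $\omega,r,r',\beta'$. In this section $s\in[r',r]$.

The norm $\|\cdot\|$ of a matrix is the sum of the moduli of its entries, and $|F|_s=\sum_m\|\hat F(m)\|e^{s|m|}$. We say that $F$ has \emph{order at least $N$} if $\hat F(m)=0$ for $|m|<N$. In this case
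\begin{equation}\label{trunc}
|F|_{s-\eta}\leq e^{-\eta N}|F|_s\qquad(0\leq\eta\leq s).
\end{equation}
The elements of $su(1,1)$ are written
$$A=A(\alpha,b)=\begin{pmatrix}i\alpha&b\\ \bar b&-i\alpha\end{pmatrix},\qquad\alpha\in\R,\ b\in\mathbb C,$$
and we put $\sigma=\operatorname{diag}(1,-1)$ and $R_m(\theta)=e^{i\tht m\sigma/2}$. A map $S:\T^d\to su(1,1)$ defines the system $X'=S(\theta+x\omega)X$. If $(\zeta,\bar\zeta)$ is a solution, the argument $\vartheta$ of $\zeta$ satisfies
\begin{equation}\label{angle}
\vartheta'=\alpha+\im(be^{-2i\vartheta}).
\end{equation}
The rotation number is $\lim\vartheta(x)/x$. For a constant system it equals
$$\varrho(A)=\varrho(\alpha,b)=\sgn(\alpha)\sqrt{(\alpha^2-|b|^2)_+}.$$

A map $B$ with values in $SU(1,1)$ takes $S$ to $B^{-1}SB-B^{-1}\partial_\omega B$. We call $B$ a \emph{conjugation} if it is defined on $\T^d$ and homotopic to a constant. Conjugations preserve the rotation number, and $|B^{-1}|_s=|B|_s$.

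\Def The \emph{normal form} with label $m\in\Z^d$ and matrix $A=A(\alpha,b)$ is
$$[m,A]=\tfrac i2\om m\sigma+R_mAR_m^{-1}.$$
It is \emph{$s$-admissible} if $|b|e^{s|m|}\leq2$. The map $R_m$ takes $[m,A]$ to $A$.

\medskip
Assume $\sup|U|\leq1$, and let $\Sigma\subset[-1,\infty)$ be the spectrum of $-\partial_x^2+U(x\omega)$. For $E\geq-1$, put $\kappa=\max(1,\sqrt{|E|})$. In the variable $\zeta=\psi'/\kappa+i\psi$, the equation $-\psi''+U\psi=E\psi$ becomes a system
$$S_E=A(\alpha,b)+F,\qquad|b|\leq1,\quad|F|_r\leq C|U|_r .$$
When we compare $E$ with nearby energies we keep $\kappa$ fixed; this does not affect rotation numbers.

By \cite{JM}, the rotation number $\rho(E)$ of $S_E$ is continuous and nondecreasing. It is locally constant exactly off $\Sigma$, and there it takes values of the form $\frac12\om m$. We put
$$I_m=\{E:\rho(E)=\tfrac12\om m\},\qquad\gamma_m=|I_m|,$$
and call $I_m$ the gap with label $m$. It may be a point, or empty. The gap $I_0$ is a half-line and the others have length at most $2$. Comparison with constant potentials gives $|\rho(E)^2-E|\leq1$ on $\Sigma$. In particular $E\leq C(1+|m|^2)$ on $I_m$.

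\Def The energy $E$ is \emph{$(K,\epsilon)$-reduced} to $[m,A(\alpha,b)]$, where $\epsilon>0$ and $|b|\leq3$, if a conjugation $B$ with $\sup_{\T^d}\|B\|\leq K$ takes $S_E$ to $[m,A]+F$ with $\sup_{\T^d}\|F\|\leq\epsilon$.

\begin{lem}\label{rot}
In this situation, $\varrho(\alpha-\epsilon,b)\leq\rho(E)-\frac12\om m\leq\varrho(\alpha+\epsilon,b)$. If $E\in\Sigma$, then $|b|\leq|\alpha|+\epsilon$.
\end{lem}

\dem The first assertion follows by comparison in \eqref{angle}. If $|b|>|\alpha|+\epsilon$, the same conjugation reduces the nearby energies with an error less than $|b|-|\alpha|$. Both bounds then vanish, so $\rho$ is locally constant and $E\notin\Sigma$. $\Box$

\subsection{Elimination of resonances}

The next lemma changes the label of a normal form without shrinking the strip.

\begin{lem}\label{diag}
Let $[m,A]$ be $s$-admissible and let $\varrho=\varrho(A)$ satisfy $|2\varrho|\geq\delta$, where $0<\delta\leq1$. There is a conjugation $P$ with $|P|_s\leq C\delta^{-2}$ which takes $[m,A]$ to the constant $i(\varrho+\frac12\om m)\sigma$. For every $j\in\Z^d$, this constant equals the normal form $[m+j,A(\varrho-\frac12\om j,0)]$.
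\end{lem}

\dem The matrix
\begin{equation}\label{P0}
P_0=\sqrt{\frac{\alpha+\varrho}{2\varrho}}\begin{pmatrix}1&z\\ \bar z&1\end{pmatrix},\qquad z=\frac{ib}{\alpha+\varrho},
\end{equation}
belongs to $SU(1,1)$ and satisfies $P_0^{-1}AP_0=i\varrho\sigma$. Take $P=R_mP_0R_m^{-1}$. The estimate follows from $|\alpha|\leq|\varrho|+2$ and $|z|e^{s|m|}\leq2/\delta$. $\Box$

\subsection{Solution of the homological equation}

Fix a normal form $\mathsf N=[m,A]$ and let $\mathcal LY=\partial_\omega Y-(\mathsf NY-Y\mathsf N)$. The functions with values in $sl(2,\mathbb C)$ split into the three-dimensional blocks
$$V_j=\{e^{i\tht j}R_mXR_m^{-1}:X\in sl(2,\mathbb C)\},\qquad j\in\Z^d.$$
These are invariant under $\mathcal L$, and $|\cdot|_s$ is additive over them. The block $V_j$ involves the harmonics $j$ and $j\pm m$.

\begin{lem}\label{lin}
Let $\mathsf N$ be $s$-admissible and $0<\delta\leq1$. If $|\om j|\geq\delta$ and $|\om j\pm2\varrho(A)|\geq\delta$, then the inverse of $\mathcal L$ on $V_j$ has norm at most $C\delta^{-3}$.
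\end{lem}

\dem The eigenvalues are $i\om j$ and $i\om j\pm2i\sqrt{\det A}$. Their moduli are at least $\delta$, also when $\det A<0$. Take the three monomials of norm one as a basis of $V_j$. By admissibility, the matrix of $\mathcal L$ is a purely imaginary diagonal matrix plus a bounded one, so its Hermitian part is bounded. After a unitary triangularization, its strictly triangular part is therefore bounded, which gives the estimate. $\Box$

\medskip\noindent
The nonlinear equation is solved as in \cite{HY}. Let $\Pi$ be a projection which retains some of the Fourier coefficients of the entries and preserves the $su(1,1)$-valued functions.

\begin{lem}\label{elim}
Suppose that $\mathcal L$ has an inverse of norm at most $\Lambda$ on the range of $\Pi$, and that $\Lambda|F|_s$ is less than a small numerical constant. There is $Y$, with $|Y|_s\leq2\Lambda|F|_s$, such that $e^Y$ takes $\mathsf N+F$ to $\mathsf N+F'$ with $\Pi F'=0$ and $|F'|_s\leq2|F|_s$. This holds for every frequency and every width.
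\end{lem}

\dem Let $Z$ be in the range of $\Pi$ and $Y=\mathcal L^{-1}Z$. Then $e^Y$ takes $\mathsf N+F$ to $\mathsf N+F'$, where
$$F'=e^{-Y}Fe^Y-\int_0^1e^{-tY}Ze^{tY}dt=:F-Z+Q(Z).$$
On the ball $|Z|_s\leq2|F|_s$, the map $Q$ is bounded by $C\Lambda|F|_s^2$ and has Lipschitz constant $C\Lambda|F|_s$, with $C$ numerical. Hence $Z\mapsto\Pi(F+Q(Z))$ has a fixed point there, and for it $F'=(1-\Pi)(F+Q(Z))$. $\Box$

\subsection{The step at a regular scale}

\begin{prop}\label{regular}
Let $0<\delta\leq1$ and assume $|\om j|\geq2\delta$ for $0<|j|\leq4N$. Let $[m,A]$ be $s$-admissible, $|m|\leq N/2$ and $|F|_s\leq c\delta^7$. There is a conjugation $B$, with $|B|_s\leq C\delta^{-2}$, which takes $[m,A]+F$ to $[m',A']+F'$, where $|m'|\leq2N$, $F'$ has order at least $N/2$, and
$$|F'|_s\leq C\delta^{-4}|F|_s,\qquad|b'|e^{s|m'|}\leq|b|e^{s|m|}+C\delta^{-4}|F|_s .$$
\end{prop}

\dem Let $\varrho=\varrho(A)$. If $|\om j-2\varrho|\geq\delta$ for $0<|j|\leq N$, we put $m'=m$ and remove the blocks $0<|j|\leq N$ by Lemmas \ref{lin} and \ref{elim}.

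Otherwise $|\om{j_0}-2\varrho|<\delta$ for some $0<|j_0|\leq N$, so that $|2\varrho|\geq\delta$. Lemma \ref{diag} gives a normal form with label $m'=m+j_0$ and matrix $A(\alpha',0)$, $|2\alpha'|<\delta$. It multiplies $|F|_s$ by at most $C\delta^{-4}$. Now Lemma \ref{lin} applies to all $0<|j|\leq4N$, and we remove these blocks.

In both cases we add the block $j=0$ to the normal form. What remains has order at least $N/2$. $\Box$

\subsection{The step at a Liouville scale}\label{liouv}

Here $d=2$. Let $k\in\Z^2$ be primitive, with $q=|k|$ large and $0<\mu=\om k<e^{-\sqrt q}$. We put
$$M=\frac1{q^2\mu},\qquad\delta=q^{-4},\qquad\eta=q^{-1/2}.$$
Thus $M$ exceeds any fixed power of $q$. If $j\notin\Z k$, then $1\leq|\det(j,k)|\leq C(|j|\mu+q|\om j|)$. Hence
\begin{equation}\label{sep}
j\notin\Z k,\ |j|\leq4M\quad\Longrightarrow\quad|\om j|\geq c/q .
\end{equation}
In each class of $\Z^2/\Z k$ we fix an element $m_*$ of least modulus, called its \emph{representative}.

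\begin{prop}\label{periodic}
Let $E\in\Sigma$. Suppose that $S_E$ is conjugate to $[m,A]+F$, where $[m,A]$ is $s$-admissible, $|m|<q/2$ and $|F|_s\leq e^{-\sqrt q}$. A conjugation $B$ with $|B|_s\leq q^C$ takes this system to one of the following.
\begin{enumerate}
\item[(I)] $i(\alpha+f(\tht k))\sigma+F'$, where $f$ is real with mean zero and $F'$ has order at least $M/2q$.
\item[(II)] $[m_*,A_*]+R_{m_*}f(\tht k)R_{m_*}^{-1}+F'$, where $m_*$ is a representative with $|m_*|\leq2M/q$, the normal form is $s$-admissible, $|\det A_*|\leq C\delta^2$, and $F'$ has order at least $M/2$.
\end{enumerate}
In both cases $F'$ and the term containing $f$ have $|\cdot|_s$-norm at most $q^{-20}$.
\end{prop}

\dem Let $\varrho=\varrho(A)$. Suppose first that $|2\varrho-\om j|\geq\delta$ for all $|j|\leq M/q$, including $j=0$. We diagonalize by Lemma \ref{diag} and keep the label. Then $\mathcal L$ is diagonal. By \eqref{sep} and Lemma \ref{elim}, we can remove everything in the blocks $|j|\leq M/q$ except the diagonal terms with $j\in\Z k$. This gives (I).

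If $|2\varrho|<\delta$, we keep the normal form. Its label is a representative because $|m|<q/2$, and $|\det A|\leq\delta^2$ by Lemma \ref{rot}.

In the remaining case, $|2\varrho|\geq\delta$ and $|2\varrho-\om j|<\delta$ for some $|j|\leq M/q$. We diagonalize and take as label the representative $m_*$ of $m+j$. It differs from $m+j$ by $lk$ with $|l|\leq4M/q^2$, so the new matrix is $A(\alpha_*,0)$ with $|\alpha_*|\leq3\delta$.

In the last two cases, \eqref{sep} and Lemmas \ref{lin} and \ref{elim} allow us to remove the blocks $j\notin\Z k$, $|j|\leq M$. This gives (II). All the losses are powers of $q$. $\Box$

\begin{prop}\label{floquet}
In both cases, a further conjugation $B'$ with $|B'|_{s-2\eta}\leq\exp(CMq^{-3/4})$ leads to a system $[m',A']+F''$ with
$$|m'|\leq M/2,\qquad|b'|e^{s|m'|}\leq1,\qquad|F''|_{s-2\eta}\leq\exp(-M/q^2).$$
\end{prop}

\dem In case (I) we remove $f$ by $B'=\exp(i\sigma\partial_\omega^{-1}f)$, whose norm is at most $2\exp(CMq^{-18})$. We take $m'=0$ and use \eqref{trunc}.

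In case (II), let $X(\varphi)$ solve $\mu X'=(A_*+f(\varphi))X$, $X(0)=I$, in the strip $|\im\varphi|\leq sq$. For $|y|\leq sq$, let $D_y$ be the value of $R_{m_*}$ at $\theta=iy(\sgn k_1,\sgn k_2)/q$. Then
$$\|D_yA_*D_y^{-1}\|\leq C,\qquad\|D_yf(\varphi)D_y^{-1}\|\leq q^{-20}\quad\text{if }\im\varphi=y.$$
Since $|\det A_*|\leq C\delta^2$, we have $\|D_ye^{tA_*}D_y^{-1}\|\leq C\delta^{-1}e^{C\delta|t|}$ for all complex $t$.

Let $|\re\varphi|\leq2\pi$. Cut the segment $[0,\varphi]$ into at most $C(1+|m_*|)$ pieces, on each of which $D_y$ changes by a bounded factor. Gronwall's inequality on each piece gives
$$\|X(\varphi)\|\leq(C/\delta)^{C(1+|m_*|)}e^{C\delta q/\mu}\leq\Lambda:=\exp(Mq^{-3/4}).$$

Choose the sign so that $\pm X(2\pi)$ has nonnegative trace. Then $\pm X(2\pi)=e^{2\pi A'/\mu}$ with $A'\in su(1,1)$, $\|A'\|\leq C\mu\Lambda$ and $|\varrho(A')|\leq\mu/4$. The map $Z(\varphi)=X(\varphi)e^{-\varphi A'/\mu}$ is $2\pi$-periodic up to sign, and it is bounded by $\Lambda^C$ in the strip. There is an integer $l$ such that $Z(\varphi)e^{-il\varphi\sigma/2}$ is periodic and homotopic to a constant. The rotation number of $A_*+f$ equals $l\mu/2+\varrho(A')$, and it is $O(\delta)$ by comparison in \eqref{angle}. Therefore $m'=m_*+lk$ satisfies $|m'|\leq CM/q$.

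It remains to make $b'$ small. Let $h=e^{-s|m'|}\geq\Lambda^{-1}$. In real coordinates, and after a rotation, $A'$ has zero diagonal. Conjugating by a real diagonal matrix of norm at most $\Lambda^C$, we can make its two entries either equal in modulus or both at most $h$. We absorb these constant matrices into $Z$. Then $b'=0$, or $\alpha'=0$, or $|b'|\leq h$.

Put $B'=R_{m_*}Z(\tht k)R_{m'}^{-1}$. It is a conjugation, bounded by $\Lambda^C$ in the strip of width $s$, so $|B'|_{s-\eta}\leq\Lambda^C$. By \eqref{trunc},
$$|F''|_{s-2\eta}\leq\Lambda^Ce^{-\eta M}\leq e^{-\eta M/2}\leq\min(h,e^{-M/q^2}).$$
If $\alpha'=0$, Lemma \ref{rot} gives $|b'|\leq h$ as well. $\Box$

\section{Iteration, rotation number and spectral gaps}\label{iter}

\subsection{Iteration}

In case (i) we may assume $\Psi(t)\geq e^{\sqrt t}$. In case (ii) we put $\Psi(t)=e^{\sqrt t}$. In both cases the integral in \eqref{brjuno} converges and $\log\Psi(t)=o(t)$. Call $N$ \emph{good} if $|\om j|\geq1/\Psi(N)$ for $0<|j|\leq N$.

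In case (i) every $N$ is good. In case (ii), if a large $N$ is not good, there is a primitive $k$ with $|k|\leq N$ and $0<\om k<e^{-\sqrt N}$, and $|k|$ tends to infinity with $N$. We are then in the situation of Section \ref{liouv}, and $4M$ is good by \eqref{sep}. In particular there are arbitrarily large good numbers.

Starting from a large good $N_0$, we define good numbers $N_n$ as follows.
\begin{itemize}
\item If $4N_n$ is good, we say that $n$ is \emph{regular} and put $N_{n+1}=4N_n$.
\item Otherwise we say that $n$ is \emph{Liouville}. We take $k,q,\mu,M$ as above for $N=4N_n$ and put $N_{n+1}=4M$. Since $N_n$ is good, $N_n<q\leq4N_n$. Since $N_0$ is large, $\mu\geq e^{-\beta'q}$, so $M\leq e^{Cq}$.
\end{itemize}
Let $\epsilon_n=\Psi(4N_n)^{-10}$ and $r_0=r$, and define
$$r_{n+1}=r_n-80\,\frac{\log\Psi(4N_{n+1})}{N_{n+1}}-2N_n^{-1/2}.$$
Since $N_{n+1}\geq4N_n$, the total loss is at most $C\int_{N_0}^\infty t^{-2}\log\Psi(t)\,dt$. We take $N_0$ so large that $r_n\geq r'$ for all $n$.

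\begin{prop}\label{iteration}
There are $\epsilon_*>0$ and numbers $K_n=e^{o(N_n)}$ with the following property. If $|U|_r\leq\epsilon_*$ and $E\in\Sigma$, then for every $n$ a conjugation $B_n$ takes $S_E$ to $[m_n,A_n]+F_n$, where
\begin{enumerate}
\item $|B_n|_{r_n}\leq K_n$ and $|F_n|_{r_n}\leq\epsilon_n$;
\item $[m_n,A_n]$ is $r_n$-admissible and $|m_n|\leq N_n/2$;
\item if $n\geq1$, then $E$ is $(K_n,e^{-r'N_n/8})$-reduced to $[m_n,A_n]$.
\end{enumerate}
\end{prop}

\dem For $n=0$ we take $m_0=0$ and $\epsilon_*=c\epsilon_0$. If $n$ is regular, we apply Proposition \ref{regular} with $N=N_n$ and $\delta=1/(2\Psi(4N))$. If $n$ is Liouville, we apply Propositions \ref{periodic} and \ref{floquet}. Since $\exp(-M/q^2)\leq\Psi(4M)^{-10}$, we can then apply Proposition \ref{regular} in the same way with $N=M$.

In both cases the new perturbation has order at least $N_{n+1}/8$, and its norm is at most $1$ in the width $r_n-2N_n^{-1/2}$. So \eqref{trunc} gives both bounds on $F_{n+1}$. The quantity $|b|e^{s|m|}$ is at most $1$ initially and after each use of Proposition \ref{floquet}. Its increments in Proposition \ref{regular} have sum less than $1$, so admissibility persists. Finally $\log K_{n+1}\leq\log K_n+o(N_{n+1})$, which gives $\log K_n=o(N_n)$. $\Box$

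\medskip\noindent
From now on $|U|_r\leq\epsilon_*$ and $n$ is large. All estimates are uniform in $E$.

At a Liouville index we need more precise information on the real torus. For a representative $m_*$, put
\begin{equation}\label{gl}
a=e^{-r'q},\qquad g=\max(e^{-r'|m_*|},\sqrt a),\qquad\ell=a/g .
\end{equation}
Thus $a\leq\ell\leq\sqrt a\leq g\leq1$.

\begin{lem}\label{real}
Let $n$ be Liouville and $E\in\Sigma$. Apply Proposition \ref{periodic} to $[m_n,A_n]+F_n$ and put $K=K_nq^C=e^{o(q)}$. In case (I), $E$ is $(K,e^{-r'M/2q})$-reduced with $b=0$. In case (II):
\begin{enumerate}
\item $|\rho(E)-\frac12\om{m_*}|\leq Cq^{-4}$, and hence $E\leq C(1+|m_*|^2)$;
\item $E$ is $(K,Ce^{-r'|m_*|})$-reduced with $b=0$;
\item $E$ is $(K,C\ell)$-reduced to $[m_*,A(\alpha,b)]$ with $|b|\leq Cg$;
\item there is a constant $C_1$ such that, if $|\alpha|-|b|\geq C_1\ell$ in item 3, then either $|\rho(E)-\frac12\om{m_*}|\leq2q^2\mu$, or $E$ is $(e^{Cq},e^{-q^2})$-reduced with $b=0$.
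\end{enumerate}
\end{lem}

\dem The oscillation of an analytic diagonal term depending only on $\tht k$ is removed by a conjugation which is diagonal and unitary on $\T^2$. This proves the claim in case (I). It also proves item 2, because the harmonics $m_*+jk$ have modulus at least $|m_*|$. Item 1 follows from Lemma \ref{rot}.

For $j\neq0$ we have $|m_*+jk|\geq\max(|m_*|,|j|q-|m_*|)\geq|j|q/2$. Considering separately $|m_*|\leq q/2$ and $|m_*|>q/2$, we obtain
\begin{equation}\label{thin}
\sum_{j\neq0}\|\hat f(j)\|e^{|j|}\leq C\ell .
\end{equation}
This gives item 3 with $A(\alpha,b)=A_*+\hat f(0)$.

For item 4, let $\varrho=\varrho(\alpha,b)$, so that $\varrho^2\geq C_1\ell|\alpha|$. If $C_1$ is large, Lemma \ref{rot} gives $|\rho(E)-\frac12\om{m_*}|\leq2|\varrho|$. We may thus assume $|\varrho|\geq q^2\mu$. The matrix \eqref{P0} satisfies $\|P_0\|^2\leq C|\alpha/\varrho|\leq e^{Cq}$. It takes $A_*+f$ to $i\varrho\sigma$ plus a term of size at most $C|\varrho|/C_1$ in the norm \eqref{thin}.

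We apply Lemma \ref{elim} on the circle, with frequency $\mu$ and width $1$, to remove the off-diagonal harmonics $|j|\leq|\varrho|/\mu$. Their divisors are at least $|\varrho|$. The remaining off-diagonal part is at most $|\varrho|e^{-q^2}$ on the real circle, and $|\varrho|\leq Cq^{-4}$. We remove the oscillation of the diagonal as before. The term $F'$ contributes at most $e^{Cq}e^{-r'M/2}$. $\Box$

\subsection{A link between the reductions and the gaps}

\begin{lem}\label{gap}
Let $E\in\Sigma$ be $(K,\epsilon)$-reduced to $[m,A(\alpha,b)]$. Put $\bar K=K+|E|+2$ and $\lambda=\sqrt{\epsilon(\epsilon+|b|)}$.
\begin{enumerate}
\item If $E$ is an endpoint of $I_{m'}$, $m'\neq0$, then $\gamma_{m'}\leq C\bar K^3(\epsilon+|b|)$. If moreover $m'\neq m$, then $\gamma_{m'}\leq C\bar K^3\epsilon$.
\item If $h=\epsilon+(|\alpha|-|b|)_+\leq c\bar K^{-3}$, then $\operatorname{dist}(E,I_m)\leq C\bar K^3h$.
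\item The fundamental solutions of $S_E$ are bounded by $CK^2(1+|x|)e^{C\lambda|x|}$.
\item If $|\rho(E')-\rho(E)|\geq\chi$, where $0<\chi\leq1$, then $|E'-E|\geq c\chi^3K^{-4}e^{-C\lambda/\chi}$.
\end{enumerate}
\end{lem}

\dem For energies within distance $1$ of $E$, and a fixed initial angle,
$$\partial_E\vartheta(1)=\frac{\int_0^1\psi^2dx}{\kappa|\zeta(1)|^2}\geq\frac c\kappa .$$
The conjugation distorts angles by a factor at most $CK^2$. Hence raising the energy by $\Delta\leq1$ raises the lifted time-one map of the reduced system by at least $c\Delta\bar K^{-3}$. On the other hand, for $\epsilon\leq h$, the time-one maps of the reduced system and of $A(\alpha\pm h,b)$ differ by at most $Ch$, by \eqref{angle}. If $\Delta=C\bar K^3h\leq1$, we obtain
\begin{equation}\label{comp}
\rho(E+\Delta)-\tfrac12\om m\geq\varrho(\alpha+h,b),\qquad\rho(E-\Delta)-\tfrac12\om m\leq\varrho(\alpha-h,b).
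\end{equation}

Suppose that $\rho(E+\Delta)=\rho(E)$ and $h>\epsilon$. Lemma \ref{rot} gives $\varrho(\alpha+h,b)\leq\varrho(\alpha+\epsilon,b)$. So $\alpha+h$ and $\alpha+\epsilon$ both lie in $[-|b|,|b|]$, and $\rho(E)=\frac12\om m$. This is impossible for $h=2\epsilon+2|b|$, and also for $h=2\epsilon$ if $m'\neq m$. The case of $E-\Delta$ is symmetric. This proves item 1, which is trivial if $\Delta>1$. Item 2 follows from \eqref{comp} and the continuity of $\rho$.

By Lemma \ref{rot} we may assume $|b|\leq|\alpha|$, after multiplying $\epsilon$ by a constant. Then $\|e^{xA}\|\leq C(1+|b||x|)$. For $C'$ large, $\epsilon\int_0^\infty(1+|b|x)e^{-C'\lambda x}dx$ is as small as we wish, and Duhamel's formula gives item 3.

Let $L$ be the bound of item 3 at $x=4/\chi$. If $|E'-E|\leq c\chi L^{-2}$, the fundamental solutions at $E$ and $E'$ differ on $[0,4/\chi]$ by a right factor close to the identity. The lifted maps over this time then differ by at most $\pi$, for every phase. Hence $|\rho(E')-\rho(E)|\leq\pi\chi/4<\chi$, which proves item 4. $\Box$

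\begin{prop}\label{gaps}
The gaps satisfy the following estimates.
\begin{enumerate}
\item Let $n$ be Liouville and let $m_*$ be a representative with $|m_*|\leq2M$. The gaps with labels $m\in m_*+\Z k$, $m\neq m_*$, $|m|\leq2M$, have total length at most $e^{o(q)}\ell$. If $m_*\neq0$, then $\gamma_{m_*}\leq e^{o(q)}g$.
\item For all large $n$, $\sum_{|m|>N_n/2}\gamma_m\leq e^{-cN_n}$.
\item For $p\geq1$, the bounded gaps meeting $[p-3,p]$ have total length at most $C\exp(-p^{2/5})$.
\end{enumerate}
\end{prop}

\dem \emph{Item 1.} Call a gap with $0<|m|\leq2M$ \emph{negligible} if $\gamma_m\leq\exp(-q^{3/2})$. There are at most $e^{Cq}$ such labels, so all the negligible gaps together have length at most $a$.

Let $E$ be an endpoint of a gap $I_m$ which is not negligible. By Lemmas \ref{real} and \ref{gap}(1), $E$ is in case (II), with a representative satisfying $|m_*|\leq q^2$. Thus $\bar K=e^{o(q)}$. By \eqref{sep} and Lemma \ref{real}(1), $m_*$ is the representative of $m$. Lemmas \ref{real}(3) and \ref{gap}(1) give $\gamma_m\leq e^{o(q)}g$ if $m=m_*$, and $\gamma_m\leq e^{o(q)}\ell$ otherwise.

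We now add up the gaps of the second kind. Those for which $|\alpha|-|b|<C_1\ell$ lie within $e^{o(q)}\ell$ of $I_{m_*}$, by Lemma \ref{gap}(2). They are disjoint from it and from each other, so their total length is at most $e^{o(q)}\ell$. For the others, Lemma \ref{real}(4) gives $m=m_*+jk$ with $|j|\leq4q^2$, so there are at most $8q^2$ of them.

\emph{Item 2.} It is enough to treat the labels $N_n/2<|m|\leq N_{n+1}/2$ and to sum over $n$. If $n$ is regular, there are at most $CN_n^d$ of them. Each differs from the label $m_n$ attached to its endpoints, and Proposition \ref{iteration} and Lemma \ref{gap}(1) apply. If $n$ is Liouville, only $Cq^4$ classes contain gaps which are not negligible. We use item 1, noting that $\ell\leq\sqrt a$, and that $g\leq e^{-r'N_n/2}$ when $|m_*|>N_n/2$.

\emph{Item 3.} We may assume that $p$ is large. The labels concerned satisfy $|m|\geq c\sqrt p$. By item 2, the indices with $N_n\geq p^{0.45}$ contribute at most $\exp(-cp^{0.45})$. There remains at most one index, for which $N_n<p^{0.45}$ and $N_{n+1}\geq c\sqrt p$. It is Liouville, with $q\leq4p^{0.45}$. In case (II) we have $|m_*|\geq c\sqrt p$. So by Lemmas \ref{real} and \ref{gap}(1), this index contributes at most $e^{Cq}(e^{-cM/q}+e^{-c\sqrt p})$. We conclude because $M/q\geq M^{0.9}\geq\max(q^2,cp^{0.45})$. $\Box$

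\medskip\noindent
Since $N_n$ is good, the rotation numbers of two gaps with labels $|m|\leq N_n/2$ differ by at least $1/(2\Psi(N_n))$. By Proposition \ref{iteration} and Lemma \ref{gap}(4),
\begin{equation}\label{far}
\text{these gaps are at mutual distance at least }e^{-o(N_n)}.
\end{equation}
Together with Proposition \ref{gaps}(2), this shows that every $E\in\Sigma$ satisfies
\begin{equation}\label{dens}
\limsup_{h\to0}\ h^{-1}|\Sigma\cap(E-h,E+h)|>0 .
\end{equation}

\subsection{Spectral measures of the finite-gap approximations}\label{meas}

For a bounded potential $v$, let $\mathfrak m_\pm$ be the Weyl functions of the two half-lines at $x=0$, with the signs which make them Herglotz functions. The diagonal Green function is
$$G_v(z)=\frac{-1}{\mathfrak m_+(z)+\mathfrak m_-(z)}=\int\frac{d\nu_v(t)}{t-z}.$$
The potential is \emph{reflectionless} on a set if $\mathfrak m_+=-\overline{\mathfrak m_-}$ almost everywhere on it. The function $\xi=\frac1\pi\arg G_v(\cdot+i0)$ takes values in $[0,1]$ and equals $\frac12$ almost everywhere on such a set.

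Write $\Sigma=[E_0,\infty)\setminus\bigcup_i(E_i^-,E_i^+)$, and let $\Sigma_N\supset\Sigma$ be obtained by removing only the intervals with $i\leq N$. Let $\mathcal R_N$ be the set of reflectionless potentials with spectrum $\Sigma_N$. By the trace formula \eqref{fg} below, all these potentials are bounded by $|E_0|+\sum_i(E_i^+-E_i^-)$. Hence
\begin{equation}\label{unif}
\int\frac{d\nu_v(t)}{1+|t|}\leq C .
\end{equation}
The measure $\nu_v$ is absolutely continuous, with density $|G_v|/\pi$ on $\Sigma_N$. In the rest of this section $v\in\mathcal R_N$, and the estimates do not depend on $v$ or $N$.

\begin{lem}\label{local}
Let $E\in[p-3,p]$, $0<w\leq1$ and $J=[E-2w,E+2w]$. Suppose that $J\setminus\Sigma_N$ is the disjoint union of an interval $I$, possibly empty, and a set $Y$. If $X\subset[E-w,E+w]$ and $h\geq|X|+|Y|$, then
$$\nu_v(X)\leq Cp^2w^{-1}\sqrt{h(h+|I|)}.$$
\end{lem}

\dem By \eqref{unif} we may assume $0<h\leq w/4$. Put $F_Y(z)=\exp\int_Y(\xi(t)-\frac12)\frac{dt}{t-z}$, define $F_I$ in the same way, and write $G_v=G_0F_IF_Y$. Then $G_0$ is a Herglotz function with $|G_0(i)|\leq C$, so $|G_0(E+iw)|\leq Cp^2/w$. Its argument is $\pi/2$ on $J$. By reflection, $\log G_0$ extends to the disc of diameter $J$ with bounded imaginary part. Therefore $|G_0(z)|\leq Cp^2/w$ for $|z-E|\leq3w/2$.

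If $x$ is an endpoint of $I$ within distance $h$ of $X$, then
$$\nu_v([x-h,x+h])\leq2h|G_v(x+ih)|,$$
and at $x+ih$ we have $|F_Y|\leq2$ and $|F_I|\leq(1+|I|/h)^{1/2}$. This gives the required bound near the endpoints.

On the rest of $X\cap\Sigma_N$ we also have $|F_I|\leq(1+|I|/h)^{1/2}$, so it is enough to show that $\int_{X\cap\Sigma_N}F_Y\leq2h$. The function $H=F_Y+F_Y^{-1}-2$ is $O(z^{-2})$, so its integral over each line $\im z=\mathrm{const}>0$ vanishes. Moreover $\re H\geq-2$ in the upper half-plane, and $H\geq0$ on $\R\setminus\overline Y$. Fatou's lemma gives $\int_{\R\setminus Y}H\leq2|Y|$. Hence $\int_{X\cap\Sigma_N}F_Y\leq2|X|+2|Y|$. $\Box$

\medskip\noindent
In case (i) put $\varkappa=1$. In case (ii) choose $\varkappa>0$ such that $(1+\varkappa)\beta'<r'$.

\begin{prop}\label{logholder}
There is $\tau_0$ such that, if $p\geq1$, $\tau\geq\max(\tau_0,p^{1/3})$, $X\subset[p-3,p]$ and $|X|\leq e^{-\tau}$, then
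$$\nu_v(X)\leq p^{-2}\tau^{-1-\varkappa}.$$
\end{prop}

\dem Suppose that, near $[p-3,p]$, the gaps with $|m|\leq N_n/2$ are at mutual distance more than $4w$, where $w\leq1$. Cover $[p-3,p]$ by $C/w$ intervals of length $2w$. Lemma \ref{local} and Proposition \ref{gaps}(2) give
\begin{equation}\label{first}
\nu_v(X)\leq Cp^2w^{-2}\left(e^{-\tau}+e^{-cN_n}\right)^{1/2}.
\end{equation}
Now choose $n$ with $N_n\leq\tau<N_{n+1}$. Since $p\leq\tau^3$, a bound of the form $e^{-c\tau}$ is sufficient. If $n$ is regular, such a bound follows from \eqref{first} and \eqref{far}.

Let $n$ be Liouville. Put $T=q+\sqrt a/\mu$ if $p<q^4$, and $T=q$ otherwise. The rotation numbers of two gaps with $|m|\leq2M$ differ by at least $\mu/2$. We apply Lemma \ref{gap}(4) to the reductions of Lemma \ref{real}. In case (I), $\lambda\leq\mu$. In case (II), item 3 of that lemma gives $\lambda\leq C\sqrt{g\ell}=C\sqrt a$. If $p\geq q^4$, then $|m_*|\geq cq^2$ and item 2 gives $\lambda\leq\mu$. So near $[p-3,p]$ these gaps are at mutual distance at least $e^{-CT}$.

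\medskip\noindent
\textbf{First case:} $\tau\geq C_2T$, with $C_2$ a large constant. Then \eqref{first}, used at the index $n+1$, gives $\nu_v(X)\leq e^{-c\tau}$.

\medskip\noindent
\textbf{Second case:} $\tau<C_2T$. Then $p<q^4$, since otherwise $\tau\geq q^{4/3}$. By \eqref{sep}, Proposition \ref{iteration} and Lemma \ref{gap}(4), two gaps with $|m|\leq2M$ whose labels lie in different classes are at distance at least $e^{-o(q)}$. For a suitable $w=e^{-o(q)}$, an interval $J$ of length $4w$ therefore meets such gaps from at most one class. By Proposition \ref{gaps}, Lemma \ref{local} applies with $|I|\leq e^{o(q)}g$ and $|Y|\leq e^{o(q)}\ell$, where $g,\ell$ are those of this class (or of any class, if $J$ meets none). Since $g\ell=a$, summing over a cover gives
$$\nu_v(X)\leq e^{o(q)}\left(e^{-r'q/2}+e^{-\tau/2}\right).$$
The second term is at most $e^{-\tau/4}$, because $\tau\geq q/4$. For the first, $\beta'<r'$ gives
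$$\tau\leq C_2\left(q+e^{(\beta'-r'/2)q}\right)\leq Ce^{\beta'q/2}.$$
Thus $p^2\tau^{1+\varkappa}\leq Cq^8e^{(1+\varkappa)\beta'q/2}$, and we conclude by the choice of $\varkappa$. $\Box$

\begin{cor}\label{ui}
For each $i$, the integrals $\int_{E_i^-}^{E_i^+}|G_v|\,dE$ are bounded uniformly in $N\geq i$ and $v\in\mathcal R_N$. Moreover
\begin{equation}\label{tail}
\lim_{i_0\to\infty}\ \sup_N\ \sup_{v\in\mathcal R_N}\ \sum_{i_0<i\leq N}\int_{E_i^-}^{E_i^+}|G_v(E)|\,dE=0 .
\end{equation}
\end{cor}

\dem Let $p\geq1$ be an integer and let $Y\subset[p-2,p-1]\setminus\Sigma_N$ have measure $y$, where $\log(1/y)\geq3\max(\tau_0,p^{1/3})+C$. Put
$$f(t)=\int_Y\frac{\sgn G_v(E)}{t-E}\,dE .$$
By \eqref{unif} and Fubini's theorem,
$$\int_Y|G_v|\leq Cpy+\int_{p-3}^p|f|\,d\nu_v .$$
The Hilbert transform has norm at most $Cj$ on $L^j$ for $j\geq2$. By Chebyshev's inequality,
$$|\{|f|>T\}|\leq Cy^{1/2}e^{-cT}\leq y^{1/3}e^{-cT}\qquad\text{for }T\geq y^{1/4}.$$
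We apply Proposition \ref{logholder} to these sets and integrate in $T$. For $T<y^{1/4}$ we use \eqref{unif}. The result is
\begin{equation}\label{small}
\int_Y|G_v|\leq Cpy^{1/4}+Cp^{-2}(\log1/y)^{-\varkappa}.
\end{equation}
The first assertion follows by cutting the gap into small pieces. For the second, take for $Y$ the part of the gaps $i_0<i\leq N$ which lies in $[p-2,p-1]$. By Proposition \ref{gaps}(3), \eqref{small} applies to all $p$ once $i_0$ is large. The sum over $p$ tends to zero by dominated convergence. $\Box$

\section{Almost periodicity}\label{ap}

\subsection{Finite-gap solutions}

We recall the classical description of $\mathcal R_N$; see \cite{MvM,GH}. Let
$$y(z)^2=(E_0-z)\prod_{i\leq N}(z-E_i^-)(z-E_i^+).$$
The potentials $v\in\mathcal R_N$ correspond bijectively to their Dirichlet data at $x=0$. These are points $(\lambda_i,y_i)$ with $\lambda_i\in[E_i^-,E_i^+]$ and $y_i=\pm y(\lambda_i)$; the sign records which of $\mathfrak m_\pm$ has a pole at $\lambda_i$. With $D(z)=\prod_i(z-\lambda_i)$ and suitable sign conventions,
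\begin{equation}\label{fg}
G_v=\frac D{2y},\qquad v=E_0+\sum_i(E_i^-+E_i^+-2\lambda_i),\qquad\partial_x\lambda_i=\frac{2y_i}{D'(\lambda_i)} .
\end{equation}
Let $P_l$ be the polynomial of degree less than $N$ with $\int_{E_i^-}^{E_i^+}P_l/y=\pi\delta_{il}$. The Abel map
$$\phi_l=\sum_i\int^{(\lambda_i,y_i)}\frac{P_l\,dz}y$$
is a diffeomorphism from the torus of Dirichlet data onto $\T^N$. Translation and the KdV flow preserve $\mathcal R_N$ and are linear in $\phi$.

The following identity is a form of the classical formula for the flows of the action variables. We include its proof.

\begin{lem}\label{gamma}
There are a smooth function $\Gamma_N$ on $\T^N$ and a constant $c_N$ such that
$$v=c_N+\partial_x\Gamma_N,\qquad\frac{\partial\Gamma_N}{\partial\phi_i}=\frac2\pi\int_{E_i^-}^{E_i^+}G_v(E)\,dE .$$
\end{lem}

\dem Let $Q$ be the monic polynomial of degree $N$ such that $Q/y$ has zero integral over each of the $N$ gaps. Then $\Gamma_N=-\sum_i\int^{(\l_i,y_i)}Q\,dz/y$ is single-valued. Let $W_E$ be the vector field defined by $W_E\lambda_i=(\partial_x\lambda_i)\,D(E)/(E-\lambda_i)$. By Lagrange interpolation,
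$$W_E\phi_l=2P_l(E),\qquad W_E\Gamma_N=2\left(D(E)-Q(E)\right).$$
The coefficient of $E^{N-1}$ in $W_E$ is $\partial_x$, which gives the first identity. Moreover $\int_{E_i^-}^{E_i^+}W_E\,dE/y=2\pi\,\partial/\partial\phi_i$, which gives the second. $\Box$

\subsection{A criterion for almost periodicity}

The next statement does not assume that the potential is quasi-periodic. We keep the notations of Section \ref{meas}.

\begin{thm}\label{crit}
Let $V$ be a bounded continuous potential which is reflectionless on its spectrum $\Sigma$. Assume that
\begin{enumerate}
\item $\sum_i(1+|E_i^+|)^j(E_i^+-E_i^-)<\infty$ for every $j$;
\item \eqref{dens} holds at every point of $\Sigma$;
\item the conclusions of Corollary \ref{ui} hold.
\end{enumerate}
Then the KdV equation has a solution $u$ with $u(\cdot,0)=V$ which is bounded on $\R^2$ together with all its derivatives. It is almost periodic on $\R^2$, and $u=c+\partial_x\Gamma$ with $c$ constant and $\Gamma$ almost periodic on $\R^2$.
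\end{thm}

\dem In each gap, $G_V$ is real and increasing. So there is $\lambda_i\in[E_i^-,E_i^+]$ such that $\xi=1$ on $(E_i^-,\lambda_i)$ and $\xi=0$ on $(\lambda_i,E_i^+)$. If $\lambda_i$ is interior, it is a pole of exactly one of $\mathfrak m_\pm$. Let $V_N\in\mathcal R_N$ have these Dirichlet data for $i\leq N$, and let $u_N$ be its evolution.

\medskip\noindent
\textbf{Compactness.} By the higher trace formulas \cite{Cr,GH}, the quantity
$$E_0^j+\sum_{i\leq N}\left((E_i^-)^j+(E_i^+)^j-2\lambda_i(x,t)^j\right)$$
is a nonzero multiple of $\partial_x^{2j-2}u_N$ plus a universal polynomial in the derivatives of order at most $2j-4$. By assumption 1, Landau's inequality and the equation, all derivatives of $u_N$ are bounded on $\R^2$ uniformly in $N$. A subsequence converges locally, with all derivatives, to a solution $u$.

\medskip\noindent
\textbf{The initial value.} We have
$$\log\frac{G_V(z)}{G_{V_N}(z)}=\int_{\Sigma_N\setminus\Sigma}\left(\xi(t)-\tfrac12\right)\frac{dt}{t-z}.$$
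This tends to zero locally uniformly off $\Sigma$. Its boundary values tend to zero in $L^2$, and hence almost everywhere along a subsequence. In particular $u(\cdot,0)$ and $V$ have the same function $\mathfrak m_++\mathfrak m_-$.

We use a theorem of Poltoratski and Remling \cite{PR}: if a Herglotz function is purely imaginary almost everywhere on a Borel set, then its singular measure is carried by the points at which that set has Lebesgue density zero. By assumption 2, the measure of $-1/G_V$ has no singular part on $\Sigma$. So for $V$, the measure of $\mathfrak m_\pm$ is $(2\pi|G_V|)^{-1}dE$ on $\Sigma$, plus its atoms at the $\lambda_i$, of mass $1/G_V'(\lambda_i)$.

The same description holds for $V_N$. By Fatou's lemma, each of the two measures of $u(\cdot,0)$ dominates the corresponding measure of $V$. Their sums agree, so they are equal. The Borg--Marchenko theorem gives $u(\cdot,0)=V$.

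\medskip\noindent
\textbf{Almost periodicity.} Normalize $\Gamma_N(0)=0$ and regard $\Gamma_N$ as a function on $\T^{\mathbb N}$. By Lemma \ref{gamma} and \eqref{tail}, changing all the angles of index $i>i_0$ changes $\Gamma_N$ by a quantity which tends to zero as $i_0\to\infty$, uniformly in $N$. The derivative with respect to each fixed angle is bounded uniformly in $N$. So the sequence $(\Gamma_N)$ is bounded and equicontinuous, and we may assume that it converges uniformly. Given $\epsilon>0$, there is then one trigonometric polynomial $P$ on $\T^{\mathbb N}$ such that $|\Gamma_N-P|\leq\epsilon$ for all large $N$.

Let $\phi^N(x,t)$ be the angles of $u_N$; they are affine in $(x,t)$. We may assume that $\Gamma_N\circ\phi^N$ has a weak-$*$ limit $\Gamma$ in $L^\infty(\R^2)$. The function $P\circ\phi^N$ is a sum of a fixed number of exponentials with bounded coefficients. Along a subsequence, each of them converges weak-$*$ to an exponential, or to zero if its frequency tends to infinity. Thus $\Gamma$ is within $\epsilon$ of a trigonometric polynomial. Since $\epsilon$ is arbitrary, $\Gamma$ is almost periodic.

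The constant $c_N$ is the mean value of $V_N$, so it is bounded. Passing to the limit gives $u=c+\partial_x\Gamma$. Since $u$ is uniformly continuous, $u-c$ is a uniform limit of difference quotients of $\Gamma$, and is therefore almost periodic. $\Box$

\subsection{Proof of the main results}

\textbf{Proof of Theorem \ref{main}:} By Proposition \ref{iteration} and Lemma \ref{gap}(3), the Lyapunov exponent vanishes on $\Sigma$. Kotani's theorem \cite{K} states that an ergodic potential is almost surely reflectionless on the set where this exponent vanishes. Being reflectionless on a given set is preserved under bounded locally uniform limits \cite{Re}, so $V(x)=U(x\omega)$ is reflectionless on $\Sigma$.

The assumptions of Theorem \ref{crit} follow from Proposition \ref{gaps}(3), \eqref{dens} and Corollary \ref{ui}. Taking the mean at $t=0$ gives $c=\hat U(0)$. Two bounded solutions of KdV which agree at one time agree at all times \cite{CKV}, which gives uniqueness.

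Finally, suppose that $x_j\omega\to0$ in $\T^d$. The translates $u(\cdot+x_j,\cdot)$ are relatively compact for uniform convergence on $\R^2$. Each limit point is a bounded solution with initial value $V$, and so equals $u$. Hence $x\omega\mapsto u(x,\cdot)$ extends to a continuous map from $\T^d$ into the almost periodic functions of $t$. This extension is $\mathcal U$, and $t\mapsto\mathcal U(\cdot,t)$ is almost periodic because $u$ is almost periodic on $\R^2$. $\Box$

\bigskip\noindent
\textbf{Proof of Corollary \ref{sharp}:} The first assertion is contained in Theorem \ref{main}. If $r<r_1<\beta(\omega)$, choose vectors $m_j$ of increasing modulus with $|\om{m_j}|\leq e^{-r_1|m_j|}$, and put
$$U(\theta)=\epsilon\sum_j\om{m_j}\cos\tht{m_j}.$$
Then $|U|_r=O(\epsilon)$. An almost periodic primitive of $U(x\omega)$ would have infinitely many Fourier coefficients of modulus $\epsilon/2$, which contradicts Bessel's inequality. $\Box$

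\end{document}
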